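\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsthm,amsmath}
\allowdisplaybreaks

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\bv}{\bar v}
\newcommand{\bt}{\bar\vartheta}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{The Special Lagrangian Regularizations of a\\ Non-Transverse Pair of Planes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
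Let $P_1$ and $P_2$ be distinct special Lagrangian planes in $\C^n$ whose intersection may have any dimension, and let $T$ be a special Lagrangian integral cycle asymptotic to their union. No smoothness, exactness or rate of convergence is assumed. If the planes meet in codimension at least three, then $T$ is a pair of affine planes, or the product of a Euclidean space with a Lawlor neck or with one of Joyce's paraboloids. In particular, the angle criterion is necessary for the planes to have a regularization. If the planes meet in codimension two, there is exactly one further asymptotic type, in which the two sheets separate like $(\log R)^{2+o(1)}$. Smooth examples of this type are constructed in $\C^3$.
\end{abstract}

\tableofcontents

\section{Introduction}

An oriented $n$-dimensional submanifold of $\C^n$ is \emph{special Lagrangian} if it is calibrated by the real part of $\Omega=dz_1\wedge\dots\wedge dz_n$. Harvey and Lawson \cite{hl} showed that, up to orientation, this is equivalent to the vanishing on the submanifold of $\Im\Omega$ and of the symplectic form $\omega$. Limits of such submanifolds are calibrated integral currents. In order to compactify their moduli spaces, one must know which singularities these limits have and how smooth submanifolds degenerate to them.

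The simplest singularity is a crossing of two smooth sheets. Butscher \cite{butscher} proved that a transverse crossing of two special Lagrangians with boundary can be smoothed when the tangent planes satisfy an \emph{angle criterion}; see also \cite{yilee,joyce5}. The proof glues in a \emph{local regularization} of the tangent cone, that is, a complete special Lagrangian asymptotic to it, namely a Lawlor neck \cite{lawlor}. Butscher points out that other pairs of planes would require new local regularizations. The underlying problem is thus to find all special Lagrangians asymptotic to a pair of planes.

For transverse planes the answer is now known. Imagi, Joyce and Oliveira dos Santos \cite{ijo} used Floer theory to show that the smooth, exact regularizations are the Lawlor necks. Following work of J.~Lee \cite{jlee}, both hypotheses were removed by X.~Li and Z.~Wang \cite{lw} when the angle criterion holds, and by Chang, Qiu and Zhang \cite{cqz} when it fails.

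However, two sheets need not cross transversally. Their tangent planes share a line when two double points collide, or when the sheets meet along a submanifold. The singular set of the cone then runs out to infinity, a regularization need not be graphical outside any compact set, and the arguments just cited do not apply. For cylindrical cones there is a Liouville theorem of Edelen and Sz\'ekelyhidi for minimal hypersurfaces \cite{es}. In the special Lagrangian case, Collins and Y.~Li \cite{cl} and Y.~Li \cite{yli} have proved uniqueness theorems for tangent cones with non-isolated singularities. The regularizations of a non-transverse pair of planes do not appear to have been classified, and they are the subject of this paper.

\begin{defn}
A \emph{special Lagrangian cycle} is a locally integral $n$-current $T$ in $\C^n$ that has no boundary and is calibrated by $\Re\Omega$. It is \emph{asymptotic} to the planes $P_1$ and $P_2$ if $R^{-1}T\to[P_1]+[P_2]$ as currents when $R\to\infty$.
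\end{defn}

\begin{mainthm}
Let $T$ be a special Lagrangian cycle in $\C^n$ asymptotic to two distinct planes $P_1$ and $P_2$. Put $k=\dim(P_1\cap P_2)$ and $m=n-k$. If $T$ is not the sum of two affine planes, then $P_1$ and $P_2$ satisfy the angle criterion (described below) and, up to a rigid motion and a dilation, one of the following holds.
\begin{enumerate}
\item $T=N\times\R^k$, where $N\subset\C^m$ is a Lawlor neck.
\item $k\geq1$ and $T=\Sigma\times\R^{k-1}$, where $\Sigma\subset\C^{m+1}$ is a Joyce paraboloid.
\item $m=2$, $k\geq1$ and $T=T'\times\R^{k-1}$. Here $T'\subset\C^3$ is asymptotic to two planes meeting in the $x_3$-axis, and the oscillation of $y_3=\Im z_3$ on $T'\cap B_R$ is $(\log R)^{2+o(1)}$.
\end{enumerate}
\end{mainthm}

The paraboloids were found by Joyce \cite{joyceq}. Like the Lawlor necks they are swept out by quadrics, and both families are written down in Section 3. One might expect them to be the only regularizations in every dimension, but this is not so.

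\begin{thm}\label{thm:examples}
There are smooth, properly embedded special Lagrangian submanifolds of $\C^3$, diffeomorphic to $\mathbf S^1\times\R^2$, that belong to case (3) of the Main Theorem.
\end{thm}

\noindent\textsc{Remarks:} (1) The classification is complete when $m\geq3$. When $m=2$, it identifies every $T$ whose sheets separate at most like $(\log R)^{2-\eps}$. The cycles in case (3) are \emph{not} classified here, and they are constructed only for planes that meet orthogonally along a line. (2) The list in cases (1) and (2) resembles that of Eberle, Figalli and Weiss \cite{efw} for global solutions of the obstacle problem, whose coincidence sets are built from ellipsoids and paraboloids. Case (3) has no counterpart in that list, and the methods are different.

\medskip
The angle criterion is as follows. After a special unitary change of coordinates,
\begin{equation}\label{eqn:normal}
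P_1=\R^n,\qquad P_2=e^{i\phi_1}\R\times\dots\times e^{i\phi_m}\R\times\R^k,\qquad \phi_j\in(0,\pi).
\end{equation}
Since both planes are special Lagrangian, $\sum\phi_j$ is a multiple of $\pi$; in particular $m\geq2$. The \emph{angle criterion} is that $\sum\phi_j$ equals $\pi$ or $(m-1)\pi$. Exchanging the planes exchanges these two values, so it will be assumed that $\sum\phi_j=\pi$ whenever the criterion holds. It always holds if $m\leq3$.

\section{Preliminaries}

\subsection{Outline of the Proof}

The coordinates $y_{m+1},\dots,y_n$ are harmonic on $T$ and are $o(|z|)$. If they grow more slowly than some power $|z|^{1-\eps}$, then after a rotation all but one of them are constant, and $T$ splits off $\R^{k-1}$. The idea of extracting a symmetry from a slowly growing coordinate is taken from the work of Lotay, Schulze and Sz\'ekelyhidi \cite{lss} on ancient flows. The difficulty is that these coordinates might grow almost linearly. In \cite{lss} this is excluded by a linking argument that needs the planes to have different phases. In Section 4 it is excluded by showing that a Gram determinant of the coordinate functions is almost increasing with the scale.

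What remains is the case $k=1$. Here the key fact, proved in Section 3, is that a certain function vanishing on Joyce's paraboloid is subharmonic on \emph{every} special Lagrangian cycle. (Li and Wang \cite{lw} also use a subharmonic function, a different one built from the graphing potential of a Lawlor neck.) A subharmonic function is controlled by its values away from $P_1\cap P_2$, where $T$ consists of two smooth sheets. Consequently, the region where the sheets are joined never has to be described. Section 5 sets up the linearized limits of the sheets, and Sections 6 and 7 identify $T$ for $m\geq3$ and $m=2$ respectively.

\subsection{Analysis on the Cycle}

From now on $T$ is as in the Main Theorem, is not a sum of two affine planes, and \eqref{eqn:normal} holds. Write $z_j=x_j+iy_j$, $z'=(z_1,\dots,z_m)$ and $\rho=|z'|$. Sets are understood to be intersected with the support of $T$, integrals are taken with respect to its mass measure, $\nabla$ is the tangential gradient, and $\Delta f$ is the trace of the Hessian of $f$ on the tangent plane. Constants $c,C>0$ may depend on $T$. The following standard facts will be used; see \cite{allard,ms,simon}.

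\begin{enumerate}
\item[(T1)] $T$ is stationary, so affine functions are harmonic on it. By monotonicity its density ratios are at most $2$, and $\int_{|z|>1}|z^\perp|^2|z|^{-n-2}<\infty$. A nonzero stationary integral varifold has density at least $1$ at infinity, with equality only for a plane.
\item[(T2)] The Michael--Simon inequality $\|f\|_{L^{n/(n-1)}}\leq C\int|\nabla f|$ holds for compactly supported $f$. Moreover $\sup_{B_R}f\leq CR^{-n}\int_{B_{2R}}f$ for subharmonic $f\geq0$.
\item[(T3)] Special Lagrangian cycles that converge to $[P_1]+[P_2]$ do so as varifolds, and smoothly away from $P_1\cap P_2$. This set is removable for harmonic functions that are bounded or have finite energy. Thus locally bounded harmonic functions on such cycles subconverge to a pair of harmonic functions, one on each plane.
\item[(T4)] On a Lagrangian plane, $|\nabla x_j|^2+|\nabla y_j|^2=1$ and $|(\partial/\partial x_j)^\perp|=|\nabla y_j|$. Hence $|\nabla f\cdot\nabla x_n|\leq|Df|\,|\nabla y_n|$ if $f$ is independent of $x_n$. Also $\Delta\rho^2=2m$, so the function $b(\rho)$, equal to $\rho^{2-m}$ if $m\geq3$ and to $-\log\rho$ if $m=2$, is superharmonic where $\rho>0$.
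\end{enumerate}

Put $A_\eps(R)=\{|z|\leq R,\ \rho\geq\eps R\}$.

\begin{lemma}\label{lemma:nonconc}
For each $K$ there are $\eps>0$ and $C$ such that, if $R$ is large and $f\geq0$ is subharmonic on $B_{2^lR}$, then
$$\sup_{B_R}f\leq C\sum_{j=1}^l2^{-Kj}\sup_{A_\eps(2^jR)}f+2^{-Kl}\sup_{B_{2^lR}}f.$$
\end{lemma}

\begin{proof}
The set $B_{2R}\setminus A_\eps(2R)$ has measure at most $C\eps^2R^n$ for large $R$. Thus (T2) gives $\sup_{B_R}f\leq C\sup_{A_\eps(2R)}f+C\eps^2\sup_{B_{2R}}f$, and this can be iterated.
\end{proof}

Fix a small $\eps_0$ that works for $K=10$ and write $A(R)=A_{\eps_0}(R)$. The next lemma is the classical device of P\'olya peaks.

\begin{lemma}\label{lemma:peaks}
Let $E\geq0$ be continuous on $[R_0,\infty)$. Suppose that $E(R)R^{-\gamma_-}$ is unbounded and that $E(R)R^{-\gamma_+}\to0$. Then there are $R_i\to\infty$ with $E(R_i)R_i^{-\gamma_-}\to\infty$ and $E(tR_i)\leq E(R_i)\max(t^{\gamma_-},t^{\gamma_+})$ whenever $tR_i\geq R_0$.
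\end{lemma}

\begin{proof}
Choose $S_i\to\infty$ at which $ER^{-\gamma_-}$ attains its maximum over $[R_0,S_i]$. Then let $R_i$ maximize $ER^{-\gamma_+}$ over $[S_i,\infty)$.
\end{proof}

\subsection{Transverse Planes}

Two results on transverse planes will be quoted.

\begin{thm}[{\cite[Theorem 1.1]{lw}, \cite[Theorem 1.2]{cqz}}]\label{thm:transverse}
A special Lagrangian cycle in $\C^m$, $m\geq2$, asymptotic to two transverse planes is a translate of their sum, or else the angle criterion holds and it is a translate of a Lawlor neck.
\end{thm}

\begin{thm}[Nance \cite{nance}; see also \cite{harvey}]\label{thm:nance}
Let $Q_1=e_1\wedge\dots\wedge e_m$ and $Q_2=\pm e^{i\phi_1}e_1\wedge\dots\wedge e^{i\phi_m}e_m$. Suppose that $\sum|\alpha_j|\geq\pi$ whenever $\alpha_j\in\{\phi_j,\phi_j-\pi\}$ and $-Q_2=e^{i\alpha_1}e_1\wedge\dots\wedge e^{i\alpha_m}e_m$. Then some constant $m$-form of comass one calibrates both $Q_1$ and $Q_2$.
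\end{thm}

\section{The Model Regularizations}

\subsection{Lawlor Necks and Joyce Paraboloids}

Suppose in this section that $\sum\phi_j=\pi$. Given $a_1,\dots,a_m>0$, put $P(\lambda)=\lambda^{-2}\big(\prod(1+\lambda^2/a_j)-1\big)$ and
$$y=\int_0^\lambda\frac{ds}{\sqrt{P(s)}},\qquad r_j=\sqrt{a_j+\lambda^2},\qquad\psi_j=\int_{-\infty}^\lambda\frac{ds}{(a_j+s^2)\sqrt{P(s)}}.$$
Lawlor \cite{lawlor} showed that the $a_j$ can be chosen so that $\psi_j\to\phi_j$ as $\lambda\to\infty$, and this is unaffected by multiplying them by a common factor. Regard $\lambda$ and $\xi_j=r_je^{i\psi_j}$ as functions of $y$ on an interval $I$. If $m\geq3$, normalize so that $I=(-1,1)$. If $m=2$ then $I=\R$, and the normalization will be $a_1a_2=1$.

Define $\tau\in(0,\pi)$ by $\cot\tau=\lambda\sqrt P$. Then $\psi_j'=r_j^{-2}$ and $(\lambda^2)'=2\cot\tau$. Differentiating $\sin^{-2}\tau=\prod r_j^2/a_j$ shows that $\tau=\pi-\sum\psi_j$. Consequently,
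\begin{equation}\label{eqn:ode}
\xi_j'=\frac{e^{i\tau}}{\bar\xi_j\sin\tau},\qquad
\xi_j''=\frac{S_j}{r_j^2\sin^2\tau}\,\xi_j,\qquad\text{where }S_j=\sum_{l\neq j}r_l^{-2}.
\end{equation}
Note that $\xi_j(-y)=e^{i\phi_j}\bar\xi_j(y)$. If $m\geq3$ and $t=1+y\to0$, then
\begin{equation}\label{eqn:asym}
r_j\sim c_1t^{-\beta},\qquad\psi_j\sim c_2t^{1+2\beta},\qquad\beta=\frac1{m-2},
\end{equation}
with positive constants independent of $j$.

\begin{defn}
The \emph{Lawlor neck} and the \emph{Joyce paraboloid} are
\begin{align*}
N&=\{(p_1\xi_1(y),\dots,p_m\xi_m(y)):p\in\mathbf S^{m-1},\ y\in I\},\\
\Sigma&=\big\{\big(p_1\xi_1(y),\dots,p_m\xi_m(y),\tfrac12(\lambda^2-|p|^2)+iy\big):p\in\R^m,\ y\in I\big\}.
\end{align*}
\end{defn}

The paraboloid is a properly embedded copy of $\R^{m+1}$. It is asymptotic to $P_1$ and $P_2$, because $(|\lambda|p,\frac12(\lambda^2-|p|^2))$ are parabolic coordinates on $\R^{m+1}$.

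In the rest of this section $n=m+1$ and $z_n=x+iy$. For an affine function $h$ of $y$, define
$$q^h_j=\Im\big(\overline{\xi_j(h)}\,z_j\big),\qquad j=1,\dots,m,$$
on the set where $h\in I$. The manifold $\{q^y=0\}$ is foliated by the translates of $\Sigma$ in the $x$-direction.

\begin{lemma}\label{lemma:leaves}
The special Lagrangian planes tangent to $\{q^y=0\}$ are exactly the tangent planes of the leaves. If $T$ meets $\{y\in I\}$ and $q^y$ vanishes on $T$ there, then $T$ is a single leaf.
\end{lemma}

\begin{proof}
Use the coordinates $p$, $y$ and $X=x-\frac12(\lambda^2-|p|^2)$, in which $\omega=dX\wedge dy$. A Lagrangian tangent plane is thus $\{dy=0\}$ or $\{dX=t\,dy\}$. On the first, $\Omega$ is a nonzero real multiple of $\prod\xi_j=-e^{-i\tau}\prod r_j$, which is not real. On the second,
$$\Omega=\Big(t+\frac{e^{i\tau}}{\sin\tau}\Big(1+\sum\frac{p_j^2}{r_j^2}\Big)\Big)\prod\xi_j\;dp\wedge dy,$$
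which is real exactly when $t=0$.

Under the hypothesis on $T$, it follows that $\nabla X=0$. The restriction of $T$ to the leaf through a regular point is then a nonzero cycle, and so is a multiple of that leaf. The leaf has density $2$ at infinity, so (T1) leaves room for nothing else.
\end{proof}

\subsection{A Subharmonic Function}

\begin{prop}\label{prop:sub}
For every affine function $h$ of $y$, the function $|q^h|^2$ satisfies $\Delta|q^h|^2\geq0$ on every special Lagrangian plane, at every point where $h\in I$.
\end{prop}

\begin{proof}
Write $q=q^h$. If $\nabla h=0$ then $\Delta q=0$ and there is nothing to prove. Otherwise choose an orthonormal basis $f_1,\dots,f_m,\nu$ of the plane with $\nu=\nabla h/|\nabla h|$. Multiply each $z_j$, $j\leq m$, by the constant $e^{-i\psi_j}$ taken at the given point. The basis becomes a unitary matrix with determinant $\pm e^{i\tau}$. By \eqref{eqn:ode},
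\begin{equation}\label{eqn:lapq}
\Delta q_j=\frac{S_j|\nabla h|^2}{r_j^2\sin^2\tau}\,q_j+\frac{2|\nabla h|}{r_j\sin\tau}\,B_j,\qquad B_j=\Im(e^{-i\tau}\nu_j).
\end{equation}
Completing the square gives
$$\tfrac12\Delta|q|^2\geq\sum_l|\nabla q_l|^2-\sum_jB_j^2/S_j.$$

Let $X+iY$ be the $n\times m$ matrix with columns $f_1,\dots,f_m$, and let $Y_l$ be the rows of $Y$. Since $dy(f_j)=0$, one has $Y_n=0$ and $|\nabla q_l|\geq r_l|Y_l|$. Let $M_j(s)$ be the minor of $X+isY$ with row $j$ deleted. Cramer's rule for the unitary matrix gives $|B_j|=|\Im M_j(1)|$. Since $M_j(0)$ is real,
$$|B_j|\leq\int_0^1\sum_{l\neq j,\ l\leq m}|M_{jl}(s)|\,ds,$$
where $M_{jl}(s)$ is obtained from $M_j(s)$ by replacing row $l$ with $Y_l$.

Fix $l$ and rotate the $f_j$ so that $Y_l=(|Y_l|,0,\dots,0)$; this does not change $|M_{jl}|$. Let $Z$ consist of the last $m-1$ columns of $X+isY$. Then $|M_{jl}|$ equals $|Y_l|$ times the modulus of the minor of $Z$ with rows $j$ and $l$ deleted. The columns of $Z$ have length at most $1$, so the Cauchy--Binet formula and Hadamard's inequality give $\sum_j|M_{jl}|^2\leq|Y_l|^2$. Finally, by the Cauchy--Schwarz inequality,
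$$\sum_j\frac{B_j^2}{S_j}\leq\int_0^1\sum_{j\neq l}r_l^2|M_{jl}|^2\,ds\leq\sum_lr_l^2|Y_l|^2\leq\sum_l|\nabla q_l|^2.\qedhere$$
\end{proof}

\section{Splitting off Euclidean Factors}

\subsection{The Growth of Affine Functions}

The angle criterion is not assumed in this section. For an affine function $f$, put $\|f\|_R^2=R^{-n}\int_{B_R}f^2$. A \emph{blow-down} of a space of such functions is a limit, as in (T3), of $f_i(R_i\,\cdot)/\|f_i\|_{R_i}$ with $R_i\to\infty$. Let $\mathcal S$ be the space of affine functions that are $O(|z|^{1/2})$ on $T$.

\begin{lemma}\label{lemma:growth}
(a) Blow-downs of $\mathcal S$ are pairs of constants. Hence the members of $\mathcal S$ are $O(|z|^\eps)$ on $T$ for every $\eps>0$, and their restrictions to $T$ span a space of dimension at most $2$.

(b) If $\cL$ is a space of linear functions with $\cL\cap\mathcal S=0$, then its blow-downs are pairs of linear functions, and $\|f\|_{2R}/\|f\|_R\to2$ uniformly on $\cL\setminus0$.
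\end{lemma}

\begin{proof}
This is the usual three-annulus argument. If $\alpha>0$ is not an integer, then for large $R$ the inequality $\|f\|_{2R}>2^\alpha\|f\|_R$ implies $\|f\|_{4R}>2^\alpha\|f\|_{2R}$. Otherwise (T2) and (T3) would give a pair of harmonic functions with $\|f\|_1\leq2^{-\alpha}$, $\|f\|_2=1$ and $\|f\|_4\leq2^\alpha$. This is impossible, since for such a pair $\|f\|_r^2=\sum c_jr^{2j}$ with $c_j\geq0$.

Thus for large $R$ the ratio $\|f\|_{2R}/\|f\|_R$ is at most $2^{3/4}$ on $\mathcal S$, and at most $2^{3/2}$ for every affine $f$. Liouville's theorem gives (a). In (b), each $f\neq0$ has ratio greater than $2^{1/2}$ at some large dyadic radius, and hence at all later ones. By compactness of the unit sphere of $\cL$, one radius serves for all $f$. The blow-downs therefore vanish at the origin and have subquadratic growth.
\end{proof}

The linear part of a member of $\mathcal S$ vanishes on both planes, so it is a combination of $y_{m+1},\dots,y_n$. If, after a rotation, $y_j$ is constant on $T$, then $\partial/\partial x_j$ is tangent to $T$ by (T4) and $T$ splits off a line. \emph{Remove all such factors.} The linear parts of $\mathcal S$ then form a space of dimension $d\leq1$. If $d=1$, it can be taken to be spanned by $y_n$, which is not constant on $T$. The purpose of this section is to prove the following.

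\begin{thm}[Splitting Theorem]\label{thm:split}
After this reduction, $k=d$.
\end{thm}

When $d=1$, the cycle is nearly invariant in the $x_n$-direction. Fix $\delta=1/(4n)$.

\begin{lemma}\label{lemma:slide}
If $d=1$, $r_i\to\infty$ and $|t_i|\leq r_i^{1/(1-\delta)}$, then $r_i^{-1}(T-t_i\,\partial/\partial x_n)\to[P_1]+[P_2]$.
\end{lemma}

\begin{proof}
Put $S=r_i^{1/(1-\delta)}$. By the homotopy formula, (T4) and Caccioppoli's inequality, the translation changes the value of the rescaled current on a fixed test form by at most
$$Cr_i^{-n-1}S\int_{B_{CS}}|\nabla y_n|\leq Cr_i^{-n-1}S^{n+\eps}\longrightarrow0.\qedhere$$
\end{proof}

\subsection{The Gram Determinant}

Suppose for the rest of Section 4 that $k>d$. Put $\hat n=n-d\geq3$, $\hat z=(z_1,\dots,z_{\hat n})$, $\sigma=|\hat z|$ and $\hat P_a=P_a\cap\C^{\hat n}$. Let $\cL$ be the space of real linear functions of $\hat z$, so that $\cL\cap\mathcal S=0$. All integrals are now taken over $T_s=e^{-s}T$, and $o(1)$ refers to $s\to\infty$. Put
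$$w=(1+|z|^2)^{-p},\qquad W=\frac{(1+|z|^2)^{1-p}}{2(p-1)},\qquad p=n+10,$$
so that $DW=-wz$. Consider the quadratic form $G_s(f)=\int f^2w$ on $\cL$. It is bounded, and $G_s(y_{\hat n})\to0$ because $y_{\hat n}$ vanishes on both planes. Thus $\det G_s\to0$, and it is this that will be contradicted.

The divergence theorem, applied to $f^2wz$ and to $fW\nabla f$, gives
\begin{equation}\label{eqn:gram}
\frac{d}{ds}G_s(f)=2\int\big(|\nabla f|^2W-f^2w\big)-\int f^2z^\perp\cdot Dw\geq2\int\big(|\nabla f|^2W-f^2w\big).
\end{equation}
By (T1), the function $Z(s)=\int|z^\perp|^2W$ is integrable on $[0,\infty)$.

Let $\Phi^2$ be the sum of the squares of a $G_s$-orthonormal basis. By Lemma \ref{lemma:growth}(b) and the boundedness of $G_s$,
$$c\,\sigma\leq\Phi\leq C(1+|z|)^2\quad\text{on }T_s,$$
and $G_s$-unit vectors satisfy $|Df|\leq C_\eps e^{\eps s}$. If $d=1$, then $\int|\nabla y_n|^2W\leq Ce^{-s}$, and by (T4) unit vectors satisfy
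\begin{equation}\label{eqn:xn}
|\nabla f\cdot\nabla x_n|=O(e^{-3s/4})\quad\text{locally uniformly away from }P_1\cap P_2.
\end{equation}
A count of dimensions now shows, for either value of $d$, that an orthonormal basis of $\cL$ subconverges to an orthonormal basis of the space of \emph{all} pairs of linear functions on $\hat P_1$ and $\hat P_2$.

\subsection{Cutting the Cycle in Two}

Put $\sigma_0=e^{-\delta s}(1+|z|)^{1-\delta}$. Cover the part of $T_s$ where $\sigma\geq\sigma_0$ by balls $Q$ centred in it, of radius $\sigma_Q/100$, such that the balls $2Q$ have bounded overlap. Here $\sigma_Q$ is the value of $\sigma$ at the centre. At the scale of each $Q$, the cycle $T_s$ is $o(1)$-close to the two planes, uniformly in $Q$. This is the hypothesis on $T$ if $d=0$, and is Lemma \ref{lemma:slide} if $d=1$.

Let $\chi_0(z'/\rho)\in[0,1]$ be smooth, equal to $1$ near the directions of $P_1$ and to $0$ near those of $P_2$. Put $\chi=\chi_0\min(1,\rho/(\eps_s\sigma))$, where $\eps_s\to0$ sufficiently slowly. Since $m\geq2$,
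\begin{equation}\label{eqn:chi}
\int_{2Q}|\nabla\chi|=o(\sigma_Q^{n-1})\quad\text{uniformly in }Q.
\end{equation}
A \emph{cut} is a locally Lipschitz function $\zeta$ with values in $[0,1]$ that equals $\chi$ on $\{|z|\leq1,\ \rho\geq\frac12\}$. Its \emph{cost} is $\int|\nabla\zeta|\,\Phi^2W/\sigma$.

Let $\psi_0$ be a cut-off function that rises from $0$ to $1$ between $\sigma=\sigma_0$ and $\sigma=2\sigma_0$. The set $\{\sigma\leq t\}\cap B_r$ has measure at most $Cr^dt^{\hat n}$ for $t\leq r$, and $\hat n\geq3$. Hence
\begin{equation}\label{eqn:horn}
\int|\nabla\psi_0|\,\Phi^2W/\sigma\leq Ce^{-\delta s}.
\end{equation}
In particular the cut $\psi_0\chi$ has cost $o(1)$. For each $s$, choose a cut $\zeta_1$ whose cost $\Gamma=\Gamma(s)$ is within $e^{-s}$ of the infimum, and put $\zeta_2=1-\zeta_1$. On a fixed compact part $K$ of the sheet over $P_1\setminus P_2$, the Poincar\'e inequality gives
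\begin{equation}\label{eqn:holes}
\int_K\zeta_2\leq C_K\Gamma=o(1).
\end{equation}
Here and below, each statement has a counterpart with the two sheets exchanged.

It follows that the form $\int\zeta_1f^2w$ has $\hat n$ eigenvalues near $1$ and $\hat n$ near $0$, relative to $G_s$. Let $\cL_1$ and $\cL_2$ be the respective spectral subspaces, with orthonormal bases $U=(U_j)$ and $V=(V_j)$. Define
\begin{gather*}
\cE=\int\zeta_1\big(|\nabla V|^2W+|V|^2w\big)+\int\zeta_2\big(|\nabla U|^2W+|U|^2w\big),\\
M=\Big|\int\zeta_1Vw\Big|^2+\Big|\int\zeta_2Uw\Big|^2,\qquad\Err=M+Z+\Gamma+e^{-s},\\
[f,g]_a=\int\zeta_a(\nabla f\cdot\nabla g\,W-fg\,w).
\end{gather*}

The plane $\Pi_1=\{V=0\}\subset\C^{\hat n}$ converges to $\hat P_1$, and $|V|\geq c\dist(\hat z,\Pi_1)$. Write $U_j=\ell_j+g_j$, where $\ell_j$ is $U_j$ composed with the orthogonal projection onto $\Pi_1$, and $g_j\in\cL_2$. Measuring these functions with $\zeta_1w$ and with $w$ gives
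$$|D\ell_j|\leq C+o(1)\,G_s(g_j)^{1/2}\qquad\text{and}\qquad G_s(g_j)^{1/2}\leq1+C|D\ell_j|.$$
Thus both quantities are bounded, and
\begin{equation}\label{eqn:UV}
|U|\leq C(\sigma+|V|),\qquad|\nabla U|\leq C(1+|\nabla V|).
\end{equation}

\begin{lemma}\label{lemma:compact}
Let $s_i\to\infty$, let $g_i\in\cL$ have bounded $G_{s_i}$-norm, and let $a_i>0$ satisfy $\Gamma+\int\zeta_1(|\nabla g_i|^2W+g_i^2w)\leq Ca_i$. Then $g_i/\sqrt{a_i}$ subconverges smoothly over $P_1\setminus P_2$ to an entire harmonic function $\bar g$ on $P_1$. Moreover $a_i^{-1}\int_{B_r}\zeta_1g_i^2w\to\int_{B_r\cap P_1}\bar g^2w$ for every $r$.
\end{lemma}

\begin{proof}
By \eqref{eqn:holes}, $\int_Kg_i^2\leq C_Ka_i$, which gives the smooth convergence. The limit has locally finite energy, so it is entire. The Michael--Simon inequality bounds $\zeta_1g_i^2/a_i$ locally in $L^{n/(n-1)}$, so these functions do not concentrate along $P_1\cap P_2$.
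\end{proof}

\begin{prop}\label{prop:gain}
For large $s$, $\frac{d}{ds}\log\det G_s\geq\frac14\cE-C\,\Err$.
\end{prop}

\begin{proof}
The first step is to show that every $G_s$-unit vector $g\in\cL_2$ satisfies
\begin{equation}\label{eqn:gap}
[g,g]_1\geq\tfrac14a-C\,\Err,\qquad\text{where }a=\int\zeta_1(|\nabla g|^2W+g^2w).
\end{equation}
If not, there is a sequence $s_i\to\infty$ along which $\Err=o(a)$ and $[g,g]_1\leq a/4$. Let $\bar g$ be the limit given by Lemma \ref{lemma:compact}. In $L^2(w)$ it is orthogonal to the constants because $M=o(a)$. It is orthogonal to the linear functions on $\hat P_1$ because $\int\zeta_1gUw=0$, and to $x_n$ when $d=1$ by \eqref{eqn:xn}. Its homogeneous components thus have degree at least $2$, and
$$\int_{P_1}|\nabla\bar g|^2W=\int_{P_1}\bar g\,(z\cdot\nabla\bar g)\,w\geq2\int_{P_1}\bar g^2w.$$

Along a subsequence, let $\mu_\infty$ and $\eta_\infty$ be the parts of $a^{-1}\int\zeta_1g^2w$ and of $a^{-1}\int\zeta_1|\nabla g|^2W$ that escape to infinity. Apply the divergence theorem to $\zeta_1g^2wz$, cut off so as to vanish on a large ball. The terms involving $\nabla\zeta_1$ and $z^\perp$ are at most $C(\Gamma+Z)$, and $|z|^2w\leq2pW$. Therefore
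$$(2p-n)\mu_\infty\leq2\sqrt{2p\,\mu_\infty\eta_\infty},$$
which gives $\eta_\infty\geq2\mu_\infty$. Altogether $[g,g]_1\geq(\frac13-o(1))a$. This contradiction proves \eqref{eqn:gap}.

Next, $[U_j,U_j]_1=[g_j,g_j]_1+[\ell_j,f]_1$ with $f=U_j+g_j$. Since $\ell_j$ is harmonic,
$$[\ell_j,f]_1=-\int\zeta_1f\,(D\ell_j)^\perp\cdot z^\perp\,w-\int f\,\nabla\zeta_1\cdot\nabla\ell_j\,W.$$
The vector $D\ell_j$ lies in $\Pi_1$, so $|(D\ell_j)^\perp|\leq C(|\nabla V|+d|\nabla y_n|)$. As $|f|\leq C\Phi$, it follows from \eqref{eqn:gap} that $[U_j,U_j]_1\geq-C\sqrt{\cE Z}-C\,\Err$. Now sum \eqref{eqn:gram} over the basis $(U,V)$. Use the last estimate for $[U_j,U_j]_1$ and $[V_j,V_j]_2$, and \eqref{eqn:gap} for $[V_j,V_j]_1$ and $[U_j,U_j]_2$.
\end{proof}

\subsection{Absorbing the Error Terms}

\begin{lemma}\label{lemma:mean}
$M(s)\leq\frac12M(s-1)+o(a)$, where $a=(\cE+\Gamma)(s)+(\cE+\Gamma)(s-1)$.
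\end{lemma}

\begin{proof}
Let $U',V'$ be the bases at scale $s-1$, and write $V=AV'+BU'$. By Lemma \ref{lemma:growth}(b), $G_s/G_{s-1}\to1$ uniformly, so $\|A\|\leq1+o(1)$. By Lemma \ref{lemma:compact}, along any sequence $V/\sqrt a$ and $V'/\sqrt a$ subconverge at their respective scales to harmonic maps $\bar V$ and $\bar V'$. Hence $B=O(\sqrt a)$, and $\bar V(z)-e^{-1}A\bar V'(ez)$ is linear. Thus $|\bar V(0)|\leq e^{-1}|\bar V'(0)|$. The mean value property and the same argument for $U$ finish the proof.
\end{proof}

The next proposition is the central point. Wherever the two sheets are joined, $U$ and $V$ must exchange sizes across a thin region, and the energy needed to do so is much larger than the cost of cutting there.

\begin{prop}\label{prop:cost}
$\Gamma\leq o(1)\,\cE+Ce^{-\delta s}$.
\end{prop}

\begin{proof}
Put
$$\cE_Q=\int_{2Q}\zeta_1\big(|\nabla V|^2+|V|^2/\sigma^2\big)+\zeta_2\big(|\nabla U|^2+|U|^2/\sigma^2\big).$$
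By (T4), $\dv(\hat z/\sigma^2)\geq(\hat n-2)/\sigma^2$. The divergence theorem for $\zeta_1|V|^2W\hat z/\sigma^2$ therefore gives the Hardy inequality
\begin{equation}\label{eqn:hardy}
\sum_QW_Q\,\cE_Q\leq C(\cE+\Gamma),
\end{equation}
where $W_Q$ is the value of $W$ at the centre of $Q$.

Let $\Psi=\min(|U|,|V|)$ and $\mathcal N=\{\frac12|U|\leq|V|\leq2|U|\}$. Where $|U|\leq2|V|$ one has $|V|\geq c\sigma$, and so $|\nabla U|\leq C(|\nabla V|+|V|/\sigma)$ by \eqref{eqn:UV}. This and its counterpart give
\begin{equation}\label{eqn:local}
\int_{2Q}\big(|\nabla\Psi|^2+\Psi^2/\sigma^2\big)+\int_{2Q\cap\mathcal N}\big(|\nabla U|^2+|\nabla V|^2\big)\leq C\cE_Q.
\end{equation}
Since $\Phi\leq C(\sigma+\Psi)$, (T2) gives $\Phi^2\leq C\sigma_Q^2(1+\cE_Q/\sigma_Q^n)$ on $\frac32Q$.

Let $\zeta^*$ be a fixed smooth function of $|V|/|U|$ that falls from $1$ to $0$ on $[\frac12,2]$. Fix a small $\eps>0$. Call $Q$ \emph{good} if $\cE_Q\leq\eps\sigma_Q^n$, and \emph{bad} otherwise. Three estimates are needed.

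(i) Let $Q$ be good. Since $\Psi\geq c\sigma$ on $\mathcal N$, the Sobolev inequality and \eqref{eqn:local} show that $Q\cap\mathcal N$ has measure at most $C(\cE_Q/\sigma_Q^2)^{n/(n-2)}\leq C\eps^{2/(n-2)}\cE_Q$. Thus
$$\int_Q|\nabla\zeta^*|\,\Phi^2/\sigma\leq C\int_{Q\cap\mathcal N}\big(|\nabla U|+|\nabla V|\big)\leq C\eps^{1/(n-2)}\cE_Q.$$

(ii) If $Q$ is bad, then \eqref{eqn:chi} gives $\int_Q|\nabla\chi|\,\Phi^2/\sigma\leq o(1)(\sigma_Q^n+\cE_Q)=o(1)\,\cE_Q$.

(iii) If $Q$ is good, then $\int_Q|\zeta^*-\chi|=o(\sigma_Q^n)$. To see this, split $2Q$ according to whether $\dist(\hat z,\Pi_2)$ exceeds $\eps^{1/4}\sigma_Q$. Since $|U|\geq c\dist(\hat z,\Pi_2)$, this gives $\int_{2Q}\chi\zeta_2\leq C\sqrt\eps\,\sigma_Q^n$. Hence $\int_{\frac32Q}\chi|V|^2\leq C\sqrt\eps\,\sigma_Q^{n+2}$. Now rescale any sequence of good balls, with $s\to\infty$, to unit size. By (T3), $V/\sigma_Q$ subconverges over $P_1$ to a harmonic map, which is at most $C\eps^{1/4}$ on the limiting ball. Since $\Phi\geq c\sigma$ and $\eps$ is small, $\zeta^*\to1$ over $P_1\setminus P_2$ there. Likewise $\zeta^*\to0$ over $P_2\setminus P_1$, which proves (iii).

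Take a partition of unity subordinate to the balls, and let $\psi$ be the sum of its members that belong to good balls. For large $s$,
$$\zeta=\psi_0\big(\psi\zeta^*+(1-\psi)\chi\big)$$
is a cut. Where $\psi_0\nabla\psi\neq0$, a good ball meets a bad ball $Q'$. By (iii), the cost of the term $\psi_0|\nabla\psi|\,|\zeta^*-\chi|$ there is $o(1)W_{Q'}\sigma_{Q'}^n=o(1)W_{Q'}\cE_{Q'}$. Together with (i), (ii), \eqref{eqn:horn} and \eqref{eqn:hardy}, this gives
$$\Gamma\leq\big(C\eps^{1/(n-2)}+o(1)\big)(\cE+\Gamma)+Ce^{-\delta s},$$
and $\eps$ is arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
Fix a large $s_0$ and $t\in[0,1]$, and take sums over $s=s_0+t,\dots,s_0+t+l$. Lemma \ref{lemma:mean} and Proposition \ref{prop:cost} give $\sum(M+\Gamma)\leq\eps\sum\cE+C$, where $\eps\to0$ as $s_0\to\infty$. By Proposition \ref{prop:gain},
$$\sum\frac{d}{ds}\log\det G_s\geq-C-C\sum Z.$$
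Integrating in $t$ shows that $\log\det G_{s_0+l+1}$ is bounded below independently of $l$. This contradicts $\det G_s\to0$.
\end{proof}

If $k=d=0$, the Main Theorem now follows from Theorem \ref{thm:transverse}.

\section{Analysis of the Two Sheets}

\subsection{The Linearized Limits}

From now on $k=d=1$, so that $n=m+1$ and $z_n=x+iy$. By Lemma \ref{lemma:slide}, in a region $\{\rho\geq(R_0+|z|)^{1-\delta}\}$ the cycle consists of two disjoint graphs with small gradient. Use the coordinates
$$u_j+iv_j=z_j,\quad\vartheta=y\qquad\text{and}\qquad u_j-iv_j=e^{-i\phi_j}z_j,\quad\vartheta=-y$$
on the first and second sheet respectively. On each sheet $(v,\vartheta)$ is a function of $(u,x)\in\R^m\times\R$. The form $v\cdot du+\vartheta\,dx$ is closed, and the arctangents of the eigenvalues of the Jacobian matrix $\partial(v,\vartheta)$ sum to zero.

Let $o_a=o_a(R)$ be the point of sheet $a$ over $(u,x)=(\frac12Re_1,0)$. Define the \emph{gap} and the \emph{excess} by
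$$D(R)=y(o_2)-y(o_1),\qquad E(R)=R\max_{A(R)}|\partial(v,\vartheta)|=o(R).$$
Apply Lemma \ref{lemma:growth}(a) and (T2) to $y$ minus its mean on $B_R$. It follows that $|D(R)|\sim\osc_{B_R}y$, that $D(2R)/D(R)\to1$, and that $y$ oscillates by $o(|D(R)|)$ on each sheet of $A(R)$. After replacing $z_n$ by $-z_n$ and reversing the orientation if necessary, $D>0$ for large $R$.

\begin{defn}
A \emph{normalizing sequence} with exponents $-m<\gamma_-\leq\gamma_+<1$ consists of radii $R_i\to\infty$ and positive numbers $E_i=o(R_i)$ such that $E(tR_i)\leq CE_i\max(t^{\gamma_-},t^{\gamma_+})$ whenever $tR_i\geq R_0$.
\end{defn}

\begin{prop}\label{prop:limits}
Along a normalizing sequence, the maps $E_i^{-1}\big((v,\vartheta)(R_i\,\cdot)-(v,\vartheta)(o_a)\big)$ on sheet $a$ subconverge smoothly on $\{u\neq0\}$ to a closed and coclosed form $\bv\cdot du+\bt\,dx$. The limit has the following properties, where $\rho=|u|$.
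\begin{enumerate}
\item $-\Delta\bt=|\mathbf S^{m-1}|\,\nu$ for a measure $\nu\geq0$ on the $x$-axis. The function $\bt$ depends only on $(x,\rho)$, and $\nu$ determines it up to a constant.
\item Let $Y(x,\rho)$ be $\rho^{m-1}$ times the mean of $\bv\cdot u/\rho$ on the sphere $|u|=\rho$. Then
$$\partial_xY=\rho^{m-1}\partial_\rho\bt\qquad\text{and}\qquad\partial_\rho Y=-\rho^{m-1}\partial_x\bt.$$
As $\rho\to0$, in the sense of distributions, $\rho\,\partial_\rho Y\to0$ and $Y\to Y_0$, where $Y_0'=-\nu$.
\item If $m\geq3$ or $\gamma_->-1$, then $\bv=Y\rho^{-m}u$ up to a constant.
\end{enumerate}
In particular, the limit is constant if $m\geq3$ and $Y_0=0$, or if $\gamma_->1-m$ and $\nu=0$. If $E_i=E(R_i)$, it cannot be constant on both sheets.
\end{prop}

\begin{proof}
Put $\gamma=\max(\gamma_+,\frac12)$. Lemma \ref{lemma:nonconc}, applied to $(y(o_1)-y)_+$ and $(y-y(o_2))_+$, gives
\begin{equation}\label{eqn:onesided}
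y(o_1)-CE_it^\gamma\leq y\leq y(o_2)+CE_it^\gamma\qquad\text{on }B_{tR_i},\quad t\geq1.
\end{equation}
Thus the normalized $\vartheta$ is locally bounded below, and subconverges by Harnack's inequality. So does the normalized $v$, by integrating $\partial_xv=\partial_u\vartheta$ from $x=0$. The limit is coclosed because $E_i=o(R_i)$.

Since $\bt\geq-C(1+\rho+|x|)^\gamma$, it extends superharmonically across the axis, and the means of $|\bt|$ on large balls grow sublinearly. Two such functions with the same Laplacian differ by a constant. This proves (1), and (2) follows from the equations and the divergence theorem.

The form $(\bv-Y\rho^{-m}u)\cdot du$ is independent of $x$, closed and coclosed, and has no flux through spheres. Its homogeneous components have integer degree, at least $0$ or at most $-m$, except for the angular form of degree $-1$ when $m=2$. The growth bounds therefore give (3). Finally, if $\nu=0$ then $\bt$ and $Y$ are constant, and $Y=0$ if $\gamma_->1-m$.
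\end{proof}

\subsection{Bounds for the Excess}

Put $\kappa(R)=R^{-\delta/4}$ if $m\geq3$, and $\kappa(R)=D(R)/\log R$ if $m=2$.

\begin{lemma}\label{lemma:barrier}
Suppose that a normalizing sequence satisfies $\kappa(R_i)\leq E_i=o(D(R_i))$. Then for each $t$ and large $i$, on the part of sheet $a$ in $B_{tR_i}\cap\{\rho\geq R_i^{1-\delta/2}\}$,
$$\vartheta-\vartheta(o_a)\leq C_tE_i+C\kappa(R_i)\,b(\rho/R_i).$$
\end{lemma}

\begin{proof}
Put $t_i=D/E_i$, so that $t_i\to\infty$ and $t_i\leq R_i^{\delta/2}$. By \eqref{eqn:onesided}, $\osc y\leq CD$ on $B_{t_iR_i}$. Thus for a large constant $C'$, the function
$$f=\big(\vartheta-\vartheta(o_a)-C'\kappa\,b(\rho/R_i)\big)_+$$
vanishes on sheet $a$ near $\{\rho=R_i^{1-\delta/2}\}$. Extended by zero to the rest of $T\cap B_{t_iR_i}$, it is subharmonic by (T4). It is at most $CD$ there, and at most $CtE_i$ on $A(tR_i)$. Now apply Lemma \ref{lemma:nonconc}.
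\end{proof}

\begin{prop}\label{prop:upper}
$E\leq C\kappa$.
\end{prop}

\begin{proof}
First, $E=O(R^\eps)$ for every $\eps\in(0,1)$. Since $\partial v\to0$, it suffices to prove this bound for $R^2\max_{A(R)}|\partial^2v|$, which is $o(R)$. Suppose that it fails, and apply Lemma \ref{lemma:peaks} with exponents $\eps$ and $1$. Subtract affine functions from $v$, which preserves the equation $g^{jl}\partial_j\partial_lv=0$ of a minimal graph, and normalize. The limit is harmonic with nonzero Hessian. It is independent of $x$ up to a linear term, since $\partial_xv=\partial_u\vartheta$ and $y=O(|z|^\eps)$. But a harmonic function on $\R^m\setminus0$ whose Hessian is at most $C\max(\rho^{\eps-2},\rho^{-1})$ is affine, a contradiction.

Now suppose that $E/\kappa$ is unbounded. Lemma \ref{lemma:peaks}, applied to $E/\kappa$ with exponents $0$ and $\frac12$, gives a normalizing sequence with exponents $-\frac14$ and $\frac34$ such that $E_i=E(R_i)\gg\kappa(R_i)$. If $E_i\geq cD$, then $\bt$ is constant. If $E_i=o(D)$, then $\bt$ is locally bounded by Lemma \ref{lemma:barrier}. In either case $\nu=0$ on both sheets, which contradicts Proposition \ref{prop:limits}.
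\end{proof}

Suppose that $E$ decays like a negative power of $R$, as it always does when $m\geq3$. Then $v$ and $y$ have limits on each sheet of $A(R)$. After a translation and a dilation, $v\to0$ on both sheets, while $y\to-1$ on the first and $y\to1$ on the second. By \eqref{eqn:onesided}, $|y|\leq1$ on $T$. In this situation, add $1$ to $\vartheta$, so that $\vartheta=1-|y|$ on $A(R)$. For normalizing sequences with $\gamma_+<0$, no constants then need to be subtracted, and $(\bv,\bt)$ will denote the limit of $(v,\vartheta)/E_i$.

\begin{prop}\label{prop:lower}
In this situation, a normalizing sequence with $\gamma_+<0$ satisfies
\begin{equation}\label{eqn:W11}
\int_{B_{tR_i}}|\nabla y|\leq C_tR_i^{n-1}E_i,\qquad\int_{B_{tR_i}}|\nabla y|^2\leq C_tR_i^{n-2}E_i.
\end{equation}
Consequently, $E(R)R^{m-1/2}$ is unbounded for every $m\geq2$.
\end{prop}

\begin{proof}
This is the first step of Moser's iteration for supersolutions. The function $1-|y|$ is superharmonic on $T$. Put $f=(1-|y|+E_i)^{\alpha/2}$ with $\alpha=\frac{n-2}{n-1}$. Since $0<\alpha<1$, one has $\int\eta^2|\nabla f|^2\leq C\int f^2|\nabla\eta|^2$ for cut-off functions $\eta$. Let $H(R)$ be the scale-invariant $L^{n/(n-2)}$ norm of $f^2$ on $B_R$. The Sobolev and H\"older inequalities give
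$$H(R)\leq C\sup_{A(2R)}f^2+C\eps_0^{4/n}H(2R).$$
As $\eps_0$ is small and $f$ is bounded, iteration gives $H(R)\leq CE_i^\alpha$ for $R\geq R_i$. The first estimate follows, since $|\nabla y|=Cf^{n/(n-2)}|\nabla f|$ almost everywhere. The second follows from $\int\eta|\nabla y|^2=-\int y\,\nabla y\cdot\nabla\eta$.

If $E=O(R^{1/2-m})$, then taking $E_i=R_i^{1/2-m}$ shows that $\nabla y=0$. The restrictions of $T$ to $\{y<0\}$ and $\{y\geq0\}$ are then stationary, with density $1$ at infinity. Thus they are planes, which has been excluded.
\end{proof}

\section{Planes Meeting in Codimension at Least Three}

\subsection{Necessity of the Angle Criterion}

The following proof compares two calibrations, as is done in the transverse case in \cite{jlee,cqz}. Here the second calibration is taken with respect to a deformed metric, so that the comparison detects $Y_0$ at first order.

\begin{prop}
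The planes $P_1$ and $P_2$ satisfy the angle criterion.
\end{prop}

\begin{proof}
Suppose not, so that $m\geq4$. Write $P_a=Q_a\times\R$ as oriented planes. In the notation of Theorem \ref{thm:nance}, $\sum\alpha_j$ is always an odd multiple of $\pi$. Thus $\sum|\alpha_j|\geq\pi$, and equality would imply the angle criterion. The hypothesis of that theorem therefore survives a small change of $\phi_1$.

Define real linear functions by $z_1=f+ge^{i\phi_1}$. For small $t$ of either sign, adding $2t\,df\,dg$ to the Euclidean metric changes $\phi_1$ but not the metrics of the planes. Let $\varphi$ calibrate $Q_1$ and $Q_2$ in the new metric. The new volume element on any plane is
$$\big((1+t\nabla f\cdot\nabla g)^2-t^2|\nabla f|^2|\nabla g|^2\big)^{1/2}\leq1+t\nabla f\cdot\nabla g,$$
and this bounds $\varphi$ on $m$-planes and $\varphi\wedge dx$ on $n$-planes. Put $\Omega'=dz_1\wedge\dots\wedge dz_m$ and $\Theta=\Re\Omega'-\varphi$. On a special Lagrangian plane, $\Re\Omega'\wedge dx=1-|\nabla y|^2$. Hence, for every cut-off function $\eta\geq0$,
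\begin{equation}\label{eqn:calib}
0\leq\int\eta|\nabla y|^2-t\int f\,\nabla g\cdot\nabla\eta-\frac1m\int_Td\eta\wedge(z'\lrcorner\,\Theta)\wedge dx.
\end{equation}

By Propositions \ref{prop:upper} and \ref{prop:lower} and Lemma \ref{lemma:peaks}, there is a normalizing sequence with $E_i=E(R_i)$ and exponents $\frac12-m$ and $-\delta/8$. Take $\eta=\eta_1(x/R_i)\,\eta_2(\rho/R_i)$, where $\eta_2$ falls from $1$ to $0$ on $[\eps,2\eps]$. Divide \eqref{eqn:calib} by $R_i^{n-1}E_i$.

By \eqref{eqn:W11}, the first term tends to zero. The derivative of $\eta_1$ contributes nothing to the third term. It contributes $O(\eps)$ to the second, by \eqref{eqn:W11} and because $|f|\leq C\eps R_i$ and $|\nabla g\cdot\nabla x|\leq C|\nabla y|$.

The terms involving the derivative of $\eta_2$ lie on the sheets and can be linearized. The functions $1-\Re\Omega'$ and $1+t\nabla f\cdot\nabla g-\varphi$ on oriented $m$-planes are non-negative and vanish at $Q_a$. So their difference $\Theta+t\nabla f\cdot\nabla g$ is critical there. This says that $X\lrcorner\,\Theta$ restricts to $-t\,g(X)\star df$ on $Q_1$ and to $-t\,f(X)\star dg$ on $Q_2$, for normal vectors $X$. By Cartan's formula, $X\lrcorner\,\Theta$ is the linearization of $\frac1mz'\lrcorner\,\Theta$ up to an exact form.

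On the second sheet the two linearized terms of \eqref{eqn:calib} therefore cancel. On the first sheet, where $f\approx u_1$ and $g=v_1/\sin\phi_1$, they give
$$\frac t{\sin\phi_1}\int_{\R^n}\eta_1\,\big(\bv_1\,\partial_\rho u_1-u_1\,\partial_\rho\bv_1\big)\,\eta_2'\geq-C\eps.$$
Substitute $\bv=Y\rho^{-m}u$ and let $\eps\to0$. The integral tends to $-|\mathbf S^{m-1}|\int\eta_1Y_0$. Since $t$ has either sign, $Y_0=0$. The same holds on the second sheet, and this contradicts Proposition \ref{prop:limits}.
\end{proof}

\subsection{Identification of the Cycle}

\begin{prop}\label{prop:mthree}
If $m\geq3$, then $T$ is a Joyce paraboloid.
\end{prop}

\begin{proof}
Consider a normalizing sequence with $\gamma_+<0$ and $E_i\geq R_i^{1-m/2}$; the latter means that $E_i^{2\beta}R_i\geq1$. Fix $\eps\in(0,1]$, and put $h=(1-\eps E_i)y$ and $q=q^h$. Since $|y|\leq1$, the function $|q|^2$ is defined on all of $T$, grows at most quadratically, and is subharmonic. By \eqref{eqn:asym}, on the sheets
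\begin{equation}\label{eqn:qsheet}
\pm q_j=(c_1+o(1))\,\theta^{-\beta}\big(v_j-(c_2+o(1))\,\theta^{1+2\beta}u_j\big),\qquad\theta=\vartheta+\eps E_i.
\end{equation}
Thus $|q|\leq C_\eps tE_i^{1+\beta}R_i$ on $A(tR_i)$ for $t\geq1$. By Lemma \ref{lemma:nonconc},
\begin{equation}\label{eqn:qbound}
|q|\leq C_\eps tE_i^{1+\beta}R_i\qquad\text{on all of }B_{tR_i}.
\end{equation}

Suppose that $E(R)R^{m/2-1}$ is unbounded. Lemma \ref{lemma:peaks} then gives such a sequence with $E_i=E(R_i)$, $\gamma_-=1-m/2$ and $E_i^{2\beta}R_i\to\infty$. The term $v_j$ in \eqref{eqn:qsheet} is negligible, so \eqref{eqn:qbound} shows that $\bt^{1+\beta}\rho$ is locally bounded up to the axis. Since $1/(1+\beta)<m-2$, this forces $\nu=0$, contradicting Proposition \ref{prop:limits}.

Hence $E_i=R_i^{1-m/2}$ defines a normalizing sequence, and for it $E_i^{1+\beta}R_i=R_i^{(3-m)/2}$. If $m\geq4$, letting $i\to\infty$ in \eqref{eqn:qbound} shows that $q^y=0$ on $T\cap\{|y|<1\}$.

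If $m=3$, then \eqref{eqn:qsheet} and \eqref{eqn:qbound} with $\eps=1$ give, locally up to the axis,
$$\big|Y-c_2(\rho\bt+\rho)^3\big|\leq C\rho\,(\rho\bt+\rho).$$
In this dimension $\rho\bt$ is the Poisson integral of $\nu$ on the half-plane $\{(x,\rho):\rho>0\}$. The inequality bounds it in $L^3_{\mathrm{loc}}(dx)$ as $\rho\to0$. Thus $\nu$ has a density in $L^3_{\mathrm{loc}}$, the Poisson integral converges to it in that space, and $Y_0=c_2\nu^3$. Since $Y_0'=-\nu$, either the limit vanishes or $\nu^2=\frac2{3c_2}(x_0-x)_+$ for some $x_0$. In the latter case
$$\bt^{-2}=3c_2\Big(x-x_0+\sqrt{\rho^2+(x-x_0)^2}\Big).$$
Then $\partial_x(c_2\bt^3u)=\partial_u\bt=\partial_x\bv$. Both $c_2\bt^3u$ and $\bv$ tend to zero as $x\to+\infty$, the latter by Proposition \ref{prop:limits}(2). So $\bv=c_2\bt^3u$ in either case.

It follows from \eqref{eqn:qsheet} that $\limsup_i\sup_{A(tR_i)}|q|\leq C\eps t$ for each $t\geq1$, with $C$ independent of $\eps$. Lemma \ref{lemma:nonconc} and dominated convergence give $\limsup_i\sup_{B_{R_i}}|q|\leq C\eps$. So again $q^y=0$ on $T\cap\{|y|<1\}$.

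This set is not empty, since $\nabla y\not\equiv0$ by the proof of Proposition \ref{prop:lower}. Lemma \ref{lemma:leaves} completes the proof.
\end{proof}

\section{Planes Meeting in Codimension Two}

\subsection{One-Sided and Two-Sided Limits}

Now let $m=2$, and put $c_0=(2\sin\phi_1)^{-1/2}$. Then $\lambda=2c_0\sinh y$ and $\xi_j=c_0(e^{-y}+e^{y+i\phi_j})$. Let $v^1$ and $v^2$ be the linear maps $\C^2\to\R^2$ that were called $v$ on the first and second sheet. On the other sheet, each equals $u\sin\phi_1+O(|v|)$. Given an affine function $h$ of $y$ and constant vectors $b^1,b^2$, put
\begin{equation}\label{eqn:q2}
q=e^{-h}(v^1-b^1)-e^h(v^2-b^2).
\end{equation}
Up to a translation and the factor $c_0$, this is $q^h$. Thus $|q|^2$ is subharmonic. Sending the constant term of $h$ to $\pm\infty$ shows that the same holds for the squared length of each of the two terms.

Write $\kappa=\kappa(R)$. By Proposition \ref{prop:upper}, $E_i=\kappa(R_i)$ defines a normalizing sequence with exponents $\pm\frac14$ for \emph{every} sequence $R_i\to\infty$. The resulting limits will be called \emph{$\kappa$-limits}. Also $|D(2R)-D(R)|\leq CD/\log R$, so $D(tR)\leq CD(R)$ for $1\leq t\leq R$. For such $t$, on sheet $a$ of $A_\eps(tR)$,
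\begin{equation}\label{eqn:log}
|(v,\vartheta)-(v,\vartheta)(o_a)|\leq(C\log t+C_\eps)\kappa,\qquad\text{while}\qquad\osc_{B_{R^2}}y\leq C\kappa\log R.
\end{equation}
If $h$ has slope $O(1/\kappa)$, the factors $e^{\pm h}$ therefore grow on the sheets at most like a fixed power of $t$, and vary on $B_{R^2}$ by at most a fixed power of $R$. Lemma \ref{lemma:nonconc} can then be applied with $K$ large and $2^l$ comparable to $R$, and its last term is negligible.

\begin{lemma}\label{lemma:nonzero}
Some $\kappa$-limit is not constant.
\end{lemma}

\begin{proof}
Otherwise $E=o(\kappa)$, and then $D(R^2)\sim D(R)$. By Proposition \ref{prop:lower}, there is a normalizing sequence with $E_i=E(R_i)\geq R_i^{-3/2}$ and exponents $-\frac32$ and $\frac12$. Consider the subharmonic function
$$f=e^{-20(y-y(o_1))/\kappa}\,|v^1-v^1(o_1)|^2.$$
On $A(tR_i)$, $1\leq t\leq R_i$, it is at most $Ct^2E_i^2$ on the first sheet and at most $R_i^{-10}$ on the second. On $B_{R_i^2}$ it is at most $R_i^5$. By Lemma \ref{lemma:nonconc}, $|\bv|\leq Ct$ on $B_t$ on the first sheet. Thus $\bv$ is affine, and it is constant because $\gamma_+<1$. The equations then make $\bt$ constant. The same holds on the second sheet, which is a contradiction.
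\end{proof}

\begin{prop}\label{prop:sides}
The measure $\nu$ is the same for both sheets and for all $\kappa$-limits. It is Lebesgue measure on $(-\infty,0)$, on $(0,\infty)$ or on $\R$.
\end{prop}

\begin{proof}
Take $h=\alpha(y-y(o_1))/\kappa$, so that $e^{h(o_2)}=R^\alpha$, and recall that $\kappa=R^{o(1)}$. If $0<\alpha<1$, then $e^h|v^2-v^2(o_2)|/R$ tends to zero on the second sheet. If $\alpha>1$, then $e^{-h}|v^1-v^1(o_1)|/\kappa$ does so. By \eqref{eqn:log} and Lemma \ref{lemma:nonconc}, the limit on the first sheet satisfies, locally up to the axis,
$$e^{\alpha\bt}\rho\leq C_\alpha\quad(0<\alpha<1),\qquad e^{-\alpha\bt}|\bv|\leq C_\alpha\quad(\alpha>1).$$
Now $\bt/\log(1/\rho)\to\nu$ as $\rho\to0$, so the first bound shows that $\nu$ has a density with values in $[0,1]$. This convergence then holds at every Lebesgue point, and $Y\to Y_0$ locally uniformly. The second bound shows that $Y_0=0$ at each Lebesgue point where $\nu<1$. Also $Y_0(0)=0$, because $\gamma_->-1$. Since $Y_0'=-\nu$, it follows that $\nu$ is Lebesgue measure outside an interval $[x_-,x_+]$ and zero inside it, where $-\infty\leq x_-\leq0\leq x_+\leq\infty$.

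To compare the sheets, use $\int\nabla\eta\cdot\nabla y=0$ with $\eta=\eta_1\eta_2$ as in Section 6.1. By Lemma \ref{lemma:barrier}, \eqref{eqn:onesided} and the gradient estimate, $|\nabla y|\leq C\kappa\rho^{-1}\log(R/\rho)$ on the part of the support of $\eta$ where $\rho\geq2R^{1-\delta/2}$. On the rest of the support, $\int|\nabla y|\leq CR^{2-\delta/2}D$ by Caccioppoli's inequality. The derivative of $\eta_1$ thus contributes at most $(C\eps\log(1/\eps)+o(1))\kappa R$. Letting $\eps\to0$ shows that the two measures agree.

Doubling the radii $R_i$ halves $x_+$. The $\kappa$-limits form a compact set on which $x_+\in[0,\infty]$ is continuous, and at every large radius the normalized sheets are close to this set. So if they are close to a limit with $x_+\leq1$ at one large radius $R$, the same is true at $2R$, $4R$ and so on. Thus $x_+$ is either always infinite or bounded. In the latter case it is always zero, by dilation invariance. The same applies to $x_-$, and by Lemma \ref{lemma:nonzero} they are not both infinite.
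\end{proof}

In the \emph{two-sided} case $\nu=dx$, one has $\bt=-\log\rho$ up to a constant. Hence
$$D(2R)-D(R)=(2\log2+o(1))\,\frac{D(R)}{\log R},$$
and so $D=(\log R)^{2+o(1)}$. This is case (3) of the Main Theorem.

\subsection{The One-Sided Case}

\begin{prop}\label{prop:mtwo}
If $\nu$ is supported on a half-line, then $T$ is a Joyce paraboloid.
\end{prop}

\begin{proof}
Exchanging the planes and replacing $z_3$ by $-z_3$ reflects $\nu$, so let the half-line be $(-\infty,0)$. Put $r=\sqrt{\rho^2+x^2}$. By Proposition \ref{prop:limits}, every $\kappa$-limit is, up to additive constants,
\begin{equation}\label{eqn:model}
\bt=\log c_0-\tfrac12\log(r+x),\qquad\bv=\frac u{2(r+x)}.
\end{equation}

At radius $R$, describe a function \eqref{eqn:q2} by the six real parameters
$$h(o_1)+\tfrac12\log\tfrac R\kappa,\qquad\frac{v^1(o_1)-b^1}\kappa,\qquad-h(o_2)+\tfrac12\log\tfrac R\kappa,\qquad\frac{v^2(o_2)-b^2}\kappa.$$
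If these converge as $R\to\infty$, then $h$ has slope $(1+o(1))/\kappa$. Moreover $\pm q/\sqrt{\kappa R}$ converges on each sheet to $e^{-\bt}\bv-e^{\bt}u\sin\phi_1$, where the parameters fix the additive constants. This limit vanishes for exactly one value $\mathbf p_0$ of the parameters, the one that gives \eqref{eqn:model}.

Let $\cD(R)$ be the minimum of $\sup_{B_R}|q|/\sqrt{\kappa R}$ over parameters within distance $1$ of $\mathbf p_0$. By \eqref{eqn:log} and Lemma \ref{lemma:nonconc}, $\cD(R)\to0$, and so the minimizing parameters tend to $\mathbf p_0$. The same argument and \eqref{eqn:onesided} give, for all these parameters,
\begin{equation}\label{eqn:terms}
e^{-h}\big(|v^1-b^1|+\kappa\big)+e^h\big(|v^2-b^2|+\kappa\big)\leq C\sqrt{\kappa R}\qquad\text{on }B_R.
\end{equation}
It will be shown that $\cD(\theta R)\leq\frac12\cD(R)$ for a fixed $\theta<1$ and all large $R$. This is clear if $\cD(R)=0$, so let $R_i\to\infty$ with $\cD_i=\cD(R_i)>0$.

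\medskip\noindent\textsc{Step 1: Linearization.} For the minimizing $q$, the set $\{q=0\}$ is foliated by translates of a dilated paraboloid. For each sheet, choose the leaf whose corresponding sheet has the same value of $y$ over the base point of $o_a$. These leaves also have the limit \eqref{eqn:model}. Let $(\dot v,\dot\vartheta)$ be the difference between the graphing functions of $T$ and of the leaf, divided by $\kappa\cD_i$, in variables rescaled by $R_i$. Since $q$ vanishes on the leaf,
\begin{equation}\label{eqn:qdot}
\pm\frac{c_0\,q}{\cD_i\sqrt{\kappa R_i}}=\big(\sqrt{r+x}+o(1)\big)\,\dot v-\Big(\frac u{\sqrt{r+x}}+o(1)\Big)\,\dot\vartheta,
\end{equation}
where the coefficients converge smoothly away from the axis.

The left side is bounded by $c_0$ on $B_1$. When $m=2$ one has $r_1r_2\sin\tau=1$, so \eqref{eqn:lapq} and the bound for $B_j$ give
$$|\Delta q|\leq|\nabla h|^2|q|+2|\nabla h|\,|\nabla q|.$$
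The left side of \eqref{eqn:qdot} is therefore locally bounded in $C^1$ away from the axis.

Solve \eqref{eqn:qdot} for $\dot v$ and substitute the result into the equations
$$\partial_u\dot\vartheta=\partial_x\dot v,\qquad\partial_x\dot\vartheta+\dv_u\dot v=o(1)\,\partial(\dot v,\dot\vartheta).$$
This gives a linear system for $\partial\dot\vartheta$ whose determinant tends to $1+\rho^2/(r+x)^2$. Thus $|\partial\dot\vartheta|\leq C(1+|\dot\vartheta|)$ locally. As $\dot\vartheta$ vanishes at the base point, $(\dot v,\dot\vartheta)$ is locally bounded. It subconverges on $B_1\cap\{u\neq0\}$ to the gradient of a possibly multivalued harmonic function $f$.

\medskip\noindent\textsc{Step 2: The linear problem.} Pull $f$ back to $\C^2$ by the Hopf map $u=p\ell$, $x=\frac12(|\ell|^2-|p|^2)$, which preserves harmonicity. For $\ell>0$, the limit of \eqref{eqn:qdot} is $\ell\dot v-p\dot\vartheta=\nabla_pf$. Thus $\nabla_pf$ is single-valued, harmonic and bounded by $c_0$, and it extends across $\{p\ell=0\}$.

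It is equivariant under $(p,\ell)\mapsto(e^{it}p,e^{-it}\ell)$, and in particular odd. Its linear part is therefore $Ap+B\bar\ell$, where $A$ is real because $\nabla_pf$ is a gradient. Hence the limit of \eqref{eqn:qdot} is
$$B\sqrt{r+x}+\frac{Au}{\sqrt{r+x}}+O(r^{3/2})\qquad\text{on }B_{1/2},$$
with uniform bounds on $A$, $B$ and the remainder.

\medskip\noindent\textsc{Step 3: Improvement.} The first two terms are removed on both sheets by changing the six parameters by $O(\cD_i)$. Let $\tilde q$ be the resulting function. By \eqref{eqn:terms}, $|\tilde q|\leq C\cD_i\sqrt{\kappa R_i}$ on $B_{R_i}$. Lemma \ref{lemma:nonconc}, applied between the radii $\theta R_i$ and $R_i/2$, gives
$$\limsup_{i\to\infty}\ \sup_{B_{\theta R_i}}\frac{|\tilde q|}{\cD_i\sqrt{\kappa R_i}}\leq C\theta^{3/2}.$$
The parameters of $\tilde q$ at radius $\theta R_i$ also tend to $\mathbf p_0$. So $\limsup\cD(\theta R_i)/\cD_i\leq C\theta$, which proves the claim for small $\theta$.

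\medskip
Since $\cD$ is bounded, iterating the claim gives $\cD(R)=0$ for every large $R$. By Lemma \ref{lemma:leaves}, the sets $\{q=0\}$ obtained for different radii contain a common open piece of a paraboloid, and so they coincide. The same lemma shows that $T$ is a leaf.
\end{proof}

The Main Theorem now follows from Theorems \ref{thm:transverse} and \ref{thm:split}, Section 6, and Propositions \ref{prop:sides} and \ref{prop:mtwo}. \hfill\qedsymbol

\subsection{Construction of Two-Sided Examples}

The examples of Theorem \ref{thm:examples} are invariant under the circle action $(e^{i\alpha}z_1,e^{-i\alpha}z_2,z_3)$ studied by Joyce \cite{joyceu}. The reduction to a real Monge--Amp\`ere equation is the one used by Donaldson and Scaduto \cite{dsc}, and the rescaling of eccentric sections below is in the spirit of Daskalopoulos and Savin \cite{dsa}.

Put $s+it=iz_1z_2$. For a smooth function $\varphi(s,t)$ on $\R^2$, consider
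$$T_\varphi=\{|z_1|^2-|z_2|^2=2,\quad y=\varphi_s,\quad x=\varphi_t\},$$
a properly embedded copy of $\mathbf S^1\times\R^2$. Put $\mu=\frac12(1+s^2+t^2)^{-1/2}\,ds\wedge dt$. On the level set of $|z_1|^2-|z_2|^2$ one has $\omega=\mu+dx\wedge dy$, and the contraction of $\Omega$ with the generator of the action is $d(s+it)\wedge dz_3$. Thus $T_\varphi$ is special Lagrangian if $\varphi$ is convex and solves $\det\partial^2\varphi=\mu$. Its volume then projects to $2\pi(\varphi_{ss}+\varphi_{tt})\,ds\,dt$. The facts used below about this equation can be found in \cite{figalli}; in particular, its convex weak solutions in the plane are smooth.

\begin{proof}[Proof of Theorem \ref{thm:examples}]
Consider solutions that are even in each variable and vanish at the origin. Let the section $S_h=\{\varphi<h\}$ meet the positive $s$- and $t$-axes in intervals of length $\alpha_h$ and $\beta_h$. Put $\varphi^h=h^{-1}\varphi(\alpha_hs,\beta_ht)$. The density of $\mu$ is radially decreasing, so $\mu(S_h)\leq4\mu(\frac12S_h)$. Hence the Monge--Amp\`ere mass of $\varphi^h$ on $\{\varphi^h<1\}$ lies between two positive universal constants. With Alexandrov's estimate, this gives
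\begin{equation}\label{eqn:sections}
c\,h^2\leq\alpha_h\beta_h\,\mu(S_h)\leq Ch^2,\qquad S_{h/2}\subset\theta S_h
\end{equation}
for a universal $\theta<1$.

\medskip\noindent\textsc{Step 1: An entire solution.} Fix a small $\eps>0$. Solve the equation, with constant boundary values, on the ellipse with semi-axes $R$ and $R'\in[\eps,R]$. By \eqref{eqn:sections}, the boundary value tends to infinity with $R$, uniformly in $R'$. If $R'=\eps$ then $\beta_1<\eps$. If $R'=R$ then $\varphi$ is a fixed radial function, and $\beta_1>\eps$. So $\beta_1=\eps$ for some $R'$. By \eqref{eqn:sections}, $c/\eps\leq\alpha_1\leq C_\eps$, and the sections exhaust the plane at a rate independent of $R$. Letting $R\to\infty$ gives an entire solution with $\beta_1=\eps$ and $\alpha_1\geq c/\eps$.

\medskip\noindent\textsc{Step 2: Eccentricity persists.} Take any sequence of such entire solutions and of heights for which $\alpha_h/(1+\beta_h)\to\infty$. By \eqref{eqn:sections}, $\varphi^h$ subconverges to an entire convex function $\psi$. Its Monge--Amp\`ere measure is a positive multiple of length on the line $\{s=0\}$, because of the logarithmic divergence of $\int ds/|s|$.

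The interior $K$ of the gradient image of $\psi$ is convex, symmetric in both axes, and of infinite area. So it is a strip about an axis, or the whole plane. Almost every slope in $K$ is attained on $\{s=0\}$. The same is then true of every slope in $K$, since the contact points are locally bounded. The subdifferential of $\psi$ at the origin is bounded, so $K$ does not contain the $y$-axis, and $K=\{|y|<g\}$ for some $g$. Hence $\psi=g|s|+\psi(0,t)$. The equation and the normalization now give $\psi=|s|+t^2$.

Thus $\alpha_{4h}/\alpha_h$ is close to $4$ and $\beta_{4h}/\beta_h$ is close to $2$ whenever $\alpha_h/(1+\beta_h)$ is large, and this last ratio then increases by a definite factor. If $\eps$ is small, induction shows that $\alpha_h=h^{1+o(1)}$ and $\beta_h=h^{1/2+o(1)}$ as $h\to\infty$.

\medskip\noindent\textsc{Step 3: The asymptotic cone.} On $\partial S_h$ one has $|y|\leq Ch/\alpha_h=h^{o(1)}$ and $|t|\leq h^{1/2+o(1)}$, while $sy+tx\geq h$ by convexity. Therefore $|z|^2\geq2|s|+x^2\geq h^{1-o(1)}$, so that $|y|\leq|z|^{o(1)}$ and $|t|\leq|z|^{1+o(1)}$ on $T_\varphi$. The rescalings of $T_\varphi$ thus accumulate only on the two planes $\{z_2=\pm i\bar z_1,\ y=0\}$.

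The map $(s,t)\mapsto(s,x)$ is a diffeomorphism of $\R^2$ with Jacobian $\varphi_{tt}$. The map $(s,t)\mapsto(y,t)$ is injective with Jacobian $\varphi_{ss}$, and it sends the part of $T_\varphi$ in $B_R$ to a set of area at most $R^{1+o(1)}$. Hence the volume of $R^{-1}T_\varphi$, projected to the $(s,x)$-plane, converges to $2\pi\,ds\,dx$. This is the projected volume of the two planes, each taken once. So $T_\varphi$ is asymptotic to them.

Finally, $T_\varphi$ is connected and not simply connected, and $y$ is not constant on it. It is therefore not a pair of planes, a paraboloid or a cylinder over a Lawlor neck. By the Main Theorem it belongs to case (3).
\end{proof}

\end{document}
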